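\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\usepackage[margin=3cm]{geometry}
\newcommand{\E}{\mathbb{E}}
\newcommand{\prob}{\mathbb{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\SLE}{SLE}
\renewcommand{\epsilon}{\varepsilon}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}

\title{The impedance of a critical percolation cluster\\ and a dimension spectrum for its fjords}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study a large critical percolation cluster on the triangular lattice as an electrode with a Robin boundary condition, and determine the exponents of its impedance. If the fjords of the cluster are filled in, the anomalous exponent is $11/16$, the value predicted by Duplantier in 1999. For the cluster itself it is not $11/16$ but $55/96$, and there is a second anomalous regime, with exponent $5/6$. We also show that, for $0<b\le 3/4$, a cluster of diameter $n$ has $n^{4/3+5b/9+o(1)}$ boundary sites of harmonic measure at least $\exp(-n^b)$. The proofs compare two random walks with three percolation arms and count the necks through which a current has to pass.
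\end{abstract}

\section{Introduction}
In critical site percolation on the triangular lattice $\mathbb T$, each site is open or closed with probability $1/2$, independently. The outer boundary of a large open cluster approximates an $\SLE_6$ type loop. This loop collides with itself, and the collisions seal off fjords. The multifractal spectra of $\SLE$ describe how harmonic measure decays at the points which Brownian motion can still approach, in the bulk \cite{GMS18} and at collisions with the boundary \cite{ABV16,Sch19}.

One of the original reasons for computing such spectra was the impedance of a rough electrode, which behaves like a fractional power $\lambda^{-\beta}$ of the surface conductance $\lambda$. Halsey and Leibig \cite{HL92} proposed that $\beta=D(2)/D(0)$, where $D(q)$ are the generalized dimensions of harmonic measure. Duplantier \cite{Dup99} derived $D(2)=11/12$ and $D(0)=4/3$ for percolation and so predicted $\beta=11/16$, in agreement with the simulations of \cite{MS92}. The fjords do not enter this computation. On the lattice, however, they are not sealed, and they contain almost all of the boundary. In this article we compute the impedance with and without them.

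Let $B(x,r)$ be the set of sites within distance $r$ of $x$. Let $\cC$ be an open cluster of maximal diameter among those contained in $B(0,n)$, and let $\Omega$ be the infinite component of $\mathbb T\setminus\cC$. The \emph{hull} $H$ is the set of sites of $\Omega$ adjacent to $\cC$. A \emph{neck} is a site of $\Omega$ whose removal separates some other site of $\Omega$ from infinity, and the parts cut off in this way are the \emph{fjords}. We let $\Omega^*$ be the set of sites of $\Omega$ which lie in no fjord. The set $\Gamma=H\cap\Omega^*$ is the accessible perimeter of \cite{ADA99}.

Give each edge of $\Omega$ conductance $1$, and join each site of $H$ to the electrode by a conductance $\lambda$. The resistance $R(\lambda)$ between the electrode and the complement of $B(0,2n)$ is given by
\begin{align*}
 \frac1{R(\lambda)}=\min\{\cE_\lambda(f): f=1\text{ outside }B(0,2n)\},\qquad
 \cE_\lambda(f)=\sum_{\{x,y\}\text{ edge of }\Omega}(f(x)-f(y))^2+\lambda\sum_{x\in H}f(x)^2 .
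\end{align*}
The \emph{impedance} is $Z(\lambda)=R(\lambda)-R(\infty)$. Replacing $(\Omega,H)$ by $(\Omega^*,\Gamma)$, that is, filling in the fjords, defines $\cE^*_\lambda$, $R^*$ and $Z^*$. We write $X=n^{c+o(1)}$ if $\log X/\log n\to c$ in probability. Our main result is the following.

\begin{thm}\label{main}
Let $a>0$ and $\lambda=n^{-a}$. Then
\begin{align*}
 Z(\lambda)=n^{o(1)}\times\begin{cases}
 \lambda^{-55/96}\,n^{-11/12} & \text{if } a\le 8/5,\\
 \lambda^{-5/6}\,n^{-4/3} & \text{if } 8/5\le a\le 5/2,\\
 \lambda^{-1}\,n^{-7/4} & \text{if } a\ge 5/2,
 \end{cases}
\end{align*}
whereas
\begin{align*}
 Z^*(\lambda)=n^{o(1)}\times\begin{cases}
 \lambda^{-11/16}\,n^{-11/12} & \text{if } a\le 4/3,\\
 \lambda^{-1}\,n^{-4/3} & \text{if } a\ge 4/3.
 \end{cases}
\end{align*}
\end{thm}

Thus Duplantier's value is correct for the accessible perimeter and incorrect for the cluster itself. The fjords change the exponent, although they carry no harmonic measure in the scaling limit. The same mechanism gives a dimension spectrum inside the fjords. For $x\in H$, let $\omega(x)$ be the probability that a simple random walk from infinity makes its first step into $\cC$ from $x$.

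\begin{thm}\label{spectrum}
For every $b>0$,
\begin{align*}
 \#\{x\in H:\omega(x)\ge \exp(-n^b)\}=n^{d(b)+o(1)},\qquad d(b)=\min\Big\{\frac43+\frac{5b}9,\ \frac74\Big\}.
\end{align*}
\end{thm}

Note that $d$ interpolates between the dimension $4/3$ of the accessible perimeter and the dimension $7/4$ of the hull, which it reaches at $b=3/4$.

The exponents can be understood as follows. A fjord of diameter $s$ has surface conductance $\lambda s^{7/4}$, but it lies behind about $s^{3/4}$ necks in series. Hence the current penetrates only the fjords of diameter up to $s=\lambda^{-2/5}$. A piece of $\Gamma$ of diameter $r\ge s$ meets $(r/s)^{4/3}$ balls of radius $s$. The conductance of a piece of diameter $r$, with and without fjords, should therefore be
\begin{align}\label{eq:sigma}
 \sigma(r)=\min\{\lambda r^{7/4},\lambda^{5/6}r^{4/3}\},\qquad \sigma^*(r)=\lambda r^{4/3}.
\end{align}
If $\sigma(n)$ is small, then $Z\approx1/\sigma(n)$. Otherwise, $Z$ is the second moment of harmonic measure at the scale $r$ where $\sigma(r)=1$, and this moment is $(r/n)^{11/12}$.

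\begin{rmk}
An alternating current of frequency $\nu$ corresponds to $\lambda=i\nu$. Eliminating the sites outside $H$ from the network gives $Z(\lambda)=\sum_k c_k/(\lambda+t_k)$ with $c_k,t_k\ge0$. Hence $|Z(i\nu)|$ is within a factor $\sqrt2$ of $Z(\nu)$, and Theorem \ref{main} applies to it. Since the zeros and poles of $Z$ interlace, there is also a set $J\subset\mathbb R_+$ with
\begin{align*}
 -\frac{d\log Z(\nu)}{d\log\nu}=\int_J\frac{\nu\,dt}{(t+\nu)^2},\qquad -\arg Z(i\nu)=\int_J\frac{\nu\,dt}{t^2+\nu^2}.
\end{align*}
Integrating gives $\int_{\nu_1}^{\nu_2}\arg Z(i\nu)\,d\nu/\nu=\frac\pi2\log(Z(\nu_2)/Z(\nu_1))+O(1)$. So in a regime with exponent $\beta$, the logarithmic average of the phase tends to $-\beta\pi/2$. This is the constant phase angle law, in averaged form. The same holds for $Z^*$.
\end{rmk}

The paper is organized as follows. Section \ref{prel} collects facts about conformal maps and percolation and introduces slots, which are regions where the configuration can be resampled. In Section \ref{one} we prove upper bounds on the number of sites of various kinds and on the second moment of harmonic measure. A key step there is to show that one neck is accompanied by many. Section \ref{two} contains the matching lower bounds. In Section \ref{final} we insert these estimates into a variational formula and prove both theorems.

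Our results concern exponents only, and they depend on conformal invariance, which is why we work on $\mathbb T$. On other lattices the rules for the walk may already close the fjords, and we make no claim about the model simulated in \cite{MS92}.

Several ideas come from earlier work. The scale at which the surface conductance equals one is central in \cite{Sap94}. For domains with uniform geometry, the Robin flux was related rigorously to a second moment of harmonic measure in \cite{DDEFMM25}. The necks put $\Omega$ outside that class. The equivalence of Brownian paths and percolation arms at the level of exponents is due to Duplantier \cite{Dup99} and Lawler and Werner \cite{LW00}, and the Brownian exponent behind $11/12$ was computed in \cite{LSW02}. Slots are a version of the faces of \cite{GPS13}, which build on \cite{Kes87}. Moments of arm counts are estimated in \cite{MZ05}, and related lower tails are treated in \cite{GPS10,DHS17}. Finally, harmonic measure deep in the fjords was simulated in \cite{ASZ08,ALSZ09}, where its histogram was found to have slope very close to $-1$. This agrees with Theorem \ref{spectrum}. To our knowledge, the exponents $55/96$ and $5/6$ and the spectrum $d(b)$ have not appeared before, even as predictions.

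We end with notation. We write $A(x;r,R)=B(x,R)\setminus B(x,r)$, call $s\mathbb T$ the $s$-grid, and ignore integer parts. The symbols $\lesssim$ and $\asymp$ denote inequalities up to constants. By the Russo--Seymour--Welsh (RSW) estimates, $\prob(\diam\cC<\delta n)$ is small for large $n$ when $\delta$ is small. We therefore fix $\delta>0$, allow constants to depend on it, and make all statements about $\cC$ on the event $\{\diam\cC\ge\delta n\}$. We write $X\preceq Y$ if for all $\epsilon,p>0$, outside an event of probability $O(n^{-p})$, the bound $X\le n^\epsilon Y$ holds simultaneously for all the sites, radii and functions in question.

\section{Preliminaries}\label{prel}
We identify a site with its hexagon in the dual lattice, and a set of sites with the corresponding open subset of the plane.

\subsection{Crosscuts and chains}
Let $V$ be simply connected and write $d_V(z)=\dist(z,\partial V)$. If a boundary arc has harmonic measure at least $1/4$ from $z$, then some hyperbolic ray from $z$ to that arc has length $\lesssim d_V(z)$, see \cite[Corollary 4.18]{Pom92}. Using two such rays, we get the following.
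\begin{itemize}
\item[(G)] Each point $z$ on the hyperbolic geodesic between $x$ and $y$ lies on a crosscut of diameter $\lesssim d_V(z)$ which separates $x$ from $y$.
\end{itemize}
By a M\"obius transformation, (G) also holds when $\infty\in V$, if $d_V(z)$ is small compared with $\diam\partial V$. A \emph{quad of length $T$} is a conformal image of $(0,T)\times(0,\pi)$. Its crossings join the images of the vertical sides, and its centre is the image of the centre of the rectangle. If $T\ge\pi$, then as in (G), the centre $z$ lies on a crosscut of diameter $\lesssim d_V(z)$ which every crossing meets.

Cover a set of sites $V$ by \emph{cells}: Whitney squares of side at least $10$, and single hexagons for the rest. We say that $x$ and $y$ are \emph{$N$-linked} in $V$ if some curve in $V$ from $x$ to $y$ meets at most $N$ cells. Applying the Poincar\'e inequality, respectively the Harnack inequality, to consecutive cells, we then get
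\begin{align}\label{eq:chain}
 (f(x)-f(y))^2\lesssim N\sum_{\text{edges of }V}|\nabla f|^2,\qquad
 \prob_x(\text{the walk hits $y$ before leaving }V)\ge e^{-CN}.
\end{align}

\subsection{The hull and its necks}\label{topo}
An \emph{interface} is a path in the hexagonal lattice with open sites on one side and closed sites on the other. The boundary $\gamma=\partial\Omega$ is a simple interface loop, and the closed sites along it form a closed walk through $H$. Suppose that this walk visits a site $v$ twice. Then a crosscut of $\Omega$ inside the hexagon $v$ splits $\gamma$ into two arcs, and $v$ separates in $\Omega$ the other sites along one arc from those along the other. With the crosscut, one arc encloses a fjord and the other encloses $\cC$. Every neck arises in this way.

A self-avoiding path cannot enter a fjord and leave it again. Hence a self-avoiding path in $\Omega$ between two sites of $\Omega^*$ stays in $\Omega^*$, and $\Omega^*$ has no cut site. It follows that $\Gamma$, which is the set of sites along $\partial\Omega^*$, is a self-avoiding circuit. Its cyclic order is that of $\gamma$.

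Let $u(y)$ be the probability that the walk from $y\in\Omega$ leaves $B(0,2n)$ before visiting $H$, and set $u=0$ off $\Omega$. Then $u$ vanishes outside $\Omega^*\setminus\Gamma$, and in $B(0,2n)$ its Laplacian is the measure
\begin{align*}
 \mu(x)=\sum_{y\sim x}u(y),\qquad x\in\Gamma .
\end{align*}
We have $R(\infty)=R^*(\infty)=1/\mu(\Gamma)\asymp1$. The second moment mentioned in the introduction is
\begin{align*}
 S(r)=\sum_{x\in r\mathbb T}\mu(B(x,r))^2 .
\end{align*}

\subsection{Arms and crossings}
For $j\ge2$, we say that an annulus has $j$ \emph{arms} if it has $j$ disjoint monochromatic crossings, not all of the same colour. Let $\pi_j(r,R)$ be the probability of this for $A(0;r,R)$, where an inner radius below $10j$ is replaced by $10j$. We use the following facts, see \cite{Kes87,SW01,Nol08}. Prescribing the colours of the arms, and well separated landing zones for them, changes $\pi_j$ by at most a constant factor, and such arms can be extended along prescribed corridors at constant cost. Moreover, $\pi_j(r,\ell)\pi_j(\ell,R)\asymp\pi_j(r,R)$, and
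\begin{align}\label{eq:arms}
 \pi_j(r,R)=(r/R)^{(j^2-1)/12+o(1)}\qquad\text{as }R/r\to\infty .
\end{align}
For $j=2,\dots,6$ the exponents are $\frac14,\frac23,\frac54,2,\frac{35}{12}$. The number of disjoint crossings of an annulus of fixed ratio has exponential tails, uniformly in the scale.

For a piecewise smooth quad of length $T$, the probability of three disjoint crossings of prescribed colours converges, as the mesh tends to zero, to a limit $F(T)$ which does not depend on the colours, and
\begin{align}\label{eq:F}
 F(T)=e^{-(2+o(1))T}\qquad\text{as }T\to\infty,
\end{align}
see \cite{Smi01,SW01,CN06}. Brownian motion crosses the quad with probability of order $e^{-T}$, so three arms cost as much as two walks. We need the upper bound also for rough quads.

\begin{lem}\label{rough}
Let $\epsilon>0$. For every large $T$ there is $K$ such that the following holds. If the centre of a quad of length $T$ is at distance at least $K$ from its boundary, then the quad has three disjoint monochromatic crossings with probability at most $e^{-(2-\epsilon)T}$.
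\end{lem}
\begin{proof}
Consider a sequence of quads with $K\to\infty$. After translating, rescaling and passing to a subsequence, their uniformizing maps converge locally uniformly. We use the coordinates of the rectangle. Fix the three colours and $0<\eta'\ll\eta\ll1$.

Explore the highest crossing of the first colour, then the highest crossing of the second colour below it, and then the third. Suppose that the third exploration comes within $\eta'$ of a point of $[\eta,T-\eta]\times\{0\}$. The image of the half-annulus of radii $\eta'$ and $\eta$ around that point has large modulus, so it cannot be crossed without crossing a Euclidean annulus of large ratio, see the proof of \cite[Proposition 2.6]{KS17}. By RSW, a path of the opposite colour then blocks the third crossing, with conditional probability tending to $1$ as $\eta'\to0$.

Thus, up to a small error in probability, the three crossings can be chosen to cross $[\eta,T-\eta]\times(\eta',\pi)$. Repeating the argument from below, they can be chosen to cross $[2\eta,T-2\eta]\times(\eta',\pi-\eta')$. The image of this rectangle converges to a piecewise smooth quad of length at least $T-1$. The upper limit of the probabilities is therefore at most $8F(T-1)$, and we conclude by \eqref{eq:F}.
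\end{proof}

For a connected set $D$ of sites crossing $A(x;r,R)$, let $q(D)$ be the probability that an independent percolation has three disjoint monochromatic crossings of the annulus which avoid $D$ and its neighbours. Let $Q(x;r,R)$ be the sum of $q(D)$ over the open clusters $D$ of the annulus which cross it. This random variable depends only on the sites of the annulus.

\begin{lem}\label{qlem}
Let $\epsilon>0$ and $R\ge2r$. Then $q(D)\lesssim(r/R)^{1-\epsilon}$ for every $D$, and $\E[Q(x;r,R)]\lesssim\pi_6(r,R)$.
\end{lem}
\begin{proof}
Divide the annulus into annuli of ratio $M=e^{2T}$. Each of them, slit along a path in $D$, is a quad of length at least $T$. Choose in it a quad of length exactly $T$ which all crossings have to cross. If Lemma \ref{rough} applies to that quad, three crossings have probability at most $M^{-1+\epsilon/2}$. If not, they have to meet a given crosscut of diameter $\lesssim K$, which by RSW is even less likely once the annulus is large. The first bound follows by independence.

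Given that $D$ is a cluster, the sites outside $D$ and its neighbours are unconditioned. If they contain three crossings, then $D$ is also bordered by two disjoint closed crossings, so there are six arms. Hence $\E[Q]\le\E[N;\text{six arms}]$, where $N$ is the number of crossing clusters. By Reimer's inequality and RSW, $\prob(N\ge k)\le\pi_6(r,R)(1-c)^{k-3}$ for $k\ge3$. This gives the second bound.
\end{proof}

\subsection{Slots}\label{slots}
Let $W\ge2w$. Reveal the boundary sites of $B(z,W)$, and follow each interface which enters $B(z,W)$ until it leaves again or reaches $B(z,w)$. The endpoints on $\partial B(z,w)$ are called \emph{tips}. We say that $(z,w,W)$ is \emph{$\theta$-separated} if each tip is at distance at least $\theta w$ from all the explored arcs but its own. If this fails, then three disjoint monochromatic paths outside $B(z,w)$ leave a ball of radius $\theta w$ centred on $\partial B(z,w)$. The half-plane three-arm exponent is $2$, so by a union bound the probability of failure is small for small $\theta$, uniformly in large $w$.

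A $\theta$-separated triple with exactly $j\ge2$ tips is a \emph{$j$-slot}. Its \emph{inside} $U$ is the component of unrevealed sites containing $z$. It is bounded by $j$ monochromatic paths of alternating colours, the \emph{faces}, which meet at the tips. Recolouring $U$ does not affect the exploration. So, given $U$ and everything outside it, the colours in $U$ are independent and unbiased.

By RSW in $B(p,\theta w)$, with probability at least $c(\theta)$ there is a path of either given colour in $U$ which starts next to the explored arc ending at the tip $p$, on its side of that colour, and continues into $B(z,w)$. Consequently, arms which land in prescribed zones on $\partial B(z,w/2)$ can be \emph{attached} in this way to the faces, at a constant cost depending only on $\theta$. This is the usual gluing of \cite{Kes87,Nol08,GPS13}.

We will use it as follows. Let $j\le4$ and $s\le w/100$. Suppose that for each point $x$ of the $s$-grid in $B(z,w/4)$ we have an event which has conditional probability $\gtrsim\pi_j(s,w)$ and implies $j$ arms in $A(x;Cs,w/2)$. Let $X$ be the number of these events which occur. Two of them, at distance $\ell$, occur with probability $\lesssim\pi_j(s,\ell)^2\pi_j(\ell,w)$. By \eqref{eq:arms}, conditionally on the slot,
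\begin{align}\label{eq:pairs}
 \E[\text{number of occurring pairs at distance at most }\ell]\lesssim(\ell/w)^{1/2}\,\E[X]^2,\qquad s\le\ell\le w.
\end{align}
In particular, by the Paley--Zygmund inequality,
\begin{align}\label{eq:PZ}
 \prob\big(X\ge c(w/s)^2\pi_j(s,w)\big)\ge c .
\end{align}

\section{One-point estimates}\label{one}
We begin with a lemma which turns a one-point estimate into a uniform bound.

\begin{lem}\label{count}
Fix $M\ge2$, $\alpha\in(0,2)$, $k_0$ and $C$. For each site $x$ and $k\ge k_0$, let $G(x,k)$ be an event of probability at most $M^{-\alpha}$ which depends only on $A(x;M^k,M^{k+1})$. For $1\le s\le r\le n$ and $y\in B(0,3n)$, let $N$ be the number of points $x$ of the $s$-grid in $B(y,r)$ such that $G(x,k)$ holds whenever $k\ge k_0$ and $Cs\le M^k\le r/C$. Then $N\preceq(r/s)^{2-\alpha}$.
\end{lem}
\begin{proof}
Take grid points $x_1,\dots,x_p$, and let $d_1=r$ and $d_i=s\vee\min_{j<i}|x_i-x_j|$. Around $x_i$, keep those of the annuli in the statement which have outer radius at most $d_i/3$, except those for which some distance $|x_j-x_{j'}|$ lies in $[M^k/3,3M^{k+1}]$. There are $O(p^2)$ exceptions for each $i$, and the annuli which we keep are disjoint. So all $p$ points are counted with probability at most $C_p\prod_i(s/d_i)^\alpha$. Summing over $x_p,\dots,x_1$ in this order gives $\E[N^p]\le C_p(r/s)^{p(2-\alpha)}$. We conclude by Markov's inequality and a union bound.
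\end{proof}

\begin{cor}\label{armcount}
The number of points $x$ of the $s$-grid in $B(y,r)$ with $j$ arms in $A(x;Cs,r/C)$ is $\preceq(r/s)^{7/4}$ for $j=2$, is $\preceq(r/s)^{3/4}$ for $j=4$, and is $\preceq1$ for $j=5$. In particular, $|H\cap B(y,r)|\preceq r^{7/4}$.
\end{cor}

This already gives the bounds on resistances that we need.

\begin{lem}\label{linked}
Let $1\le r\le\delta n/10$.
\begin{enumerate}[(i)]
\item If $x,y\in H$ are connected in $\Omega\cap B(x,r)$, they are $N$-linked in $\Omega\cap B(x,3r)$ with $N\preceq r^{3/4}$.
\item If $x,y\in\Gamma$ are connected in $\Omega^*\cap B(x,r)$, they are $N$-linked in $\Omega^*\cap B(x,3r)$ with $N\preceq1$.
\end{enumerate}
\end{lem}
\begin{proof}
(i) The component $V$ of $\Omega\cap B(x,3r)$ containing $x$ is simply connected. We count the cells which meet the hyperbolic geodesic from $x$ to $y$, according to their dyadic size $w\ge1$ and their dyadic distance $t$ from $\{x,y\}$. For each $w$ there are $O(1)$ cells with $t\le C'w$, where $C'$ is a large constant.

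Suppose that $t>C'w$. By (G), a crosscut of diameter $\lesssim w$ meets the cell and separates $x$ from $y$. It intersects the given path in $B(x,r)$, so both of its ends are on $\gamma$. It thus splits $\gamma$ into two arcs, one passing by $x$ and one by $y$. Hence $\gamma$ crosses the annulus of radii $Cw$ and $t/C$ around the cell four times, which gives four arms. By Corollary \ref{armcount} there are $\preceq(t/w)^{3/4}$ such cells. We sum over $w$ and $t$.

(ii) The same argument gives four crossings by $\partial\Omega^*$. Since $\Gamma$ is self-avoiding, they yield four disjoint closed arms, and $\cC$ provides an open one. We apply Corollary \ref{armcount} with $j=5$.
\end{proof}

\subsection{The number of necks}
A \emph{chord} of $B(0,4\ell)$ is an interface arc in this ball which meets the boundary exactly at its two ends. A \emph{contact} of two distinct chords is a closed site adjacent to both. Fix a small $\epsilon>0$. Let $\cN_\ell$ be the event that some two chords have a contact in $B(0,\ell)$, but fewer than $\ell^{3/4-\epsilon}$ contacts in $B(0,2\ell)$.

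\begin{lem}\label{few}
We have $\prob(\cN_\ell)\to0$ as $\ell\to\infty$.
\end{lem}
The idea is that near one contact we can insert many more, at any of a large number of scales, and that the scale can be read off from the result.
\begin{proof}
Write $\rho=\ell^{3/4-\epsilon}$. By \eqref{eq:arms} we can choose $m$ large and then $\theta$ small so that, for large $w$, the probability that $(z,w,mw)$ has six or more tips or is not $\theta$-separated is at most $m^{-2.8}$. Fix $J$ and let $w_k=(4m)^{-k}\ell$ for $1\le k\le J$. For $y$ in the $(w_J/10)$-grid, let $z_k$ be a closest point of the $(w_k/10)$-grid. The annuli $A(z_k;w_k,mw_k)$ are disjoint. So the probability that for some $y\in B(0,2\ell)$ the above happens at more than $3J/4$ of the scales is
\begin{align*}
 \lesssim(4m)^{2J}\,2^J\,m^{-2.1J},
\end{align*}
which tends to $0$ as $J\to\infty$ since $m$ is large.

Let $I(k,z)$ be the event that $(z,w_k,mw_k)$ is a $4$-slot, and that for some colouring of its inside the two closed faces are connected there and the tips belong to two distinct chords with fewer than $\rho$ contacts in $B(0,2\ell)$. Here $z$ ranges over the $(w_k/10)$-grid in $B(0,5\ell/4)$. On $\cN_\ell$, take $y$ next to a contact. The two chords produce at least four tips at each scale. When there are exactly four, the contact shows that the closed faces are connected. Hence, for large $\ell$,
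\begin{align}\label{eq:Isum}
 \sum_{k,z}\prob(I(k,z))\ge\frac J4\big(\prob(\cN_\ell)-o_J(1)\big).
\end{align}

The event $I(k,z)$ does not depend on the colours inside the slot. Given that it occurs, consider the closed sites in $B(z,w_k/4)$ which have four arms attached to the four faces. If there is such a site, then the closed faces are connected. The two chords in the definition of $I(k,z)$ are then present, modified only inside the slot, and all these sites are contacts of them. By \eqref{eq:PZ}, with probability at least $c$ there are $\gtrsim w_k^2\pi_4(1,w_k)$ such sites, which exceeds $2\rho$ for large $\ell$. By \eqref{eq:pairs} and Markov's inequality we can also demand that no ball of radius $\eta w_k$ contains half of them, where $\eta>0$ is a small constant.

Thus $\prob(I'(k,z))\ge c\,\prob(I(k,z))$, where $I'(k,z)$ is the event that some pair of chords has
\begin{itemize}
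\item fewer than $\rho$ contacts in $B(0,2\ell)\setminus B(z,2mw_k)$, and
\item at least $\rho$ contacts in $B(z,w_k)\setminus B$, for every ball $B$ of radius $\eta w_k$.
\end{itemize}
If one pair of chords works for both $(k,z)$ and $(k',z')$, where $k'\ge k$, then $B(z',2mw_{k'})$ meets $B(z,w_k)$ and has radius larger than $\eta w_k$. So each pair works for at most $C(m,\eta)$ indices. The number of chords meeting $B(0,2\ell)$ has a bounded second moment, and therefore $\sum_{k,z}\prob(I'(k,z))\le C$. Neither $c$ nor $C$ depends on $J$. By \eqref{eq:Isum}, $\limsup_\ell\prob(\cN_\ell)\le C/J+o_J(1)$, and we let $J\to\infty$.
\end{proof}

Call a neck \emph{$s$-large} if it has four arms to distance $s$. Let $D_s(x)$ be the number of $s$-large necks, other than $x$, which separate $x$ from infinity in $\Omega$, and put
\begin{align*}
 H_s=\{x\in H:D_s(x)<s^{3/4-\epsilon}\}.
\end{align*}
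Above scale $s$, this set is no larger than the accessible perimeter.

\begin{prop}\label{shallow}
For $1\le s\le r\le n$, the set $H_s\cap B(y,r)$ can be covered by $\preceq(r/s)^{4/3}$ balls of radius $s$.
\end{prop}
\begin{proof}
Write $\ell=M^k$. Let $G(x,k)$ be the event that $A(x;20\ell,M\ell/2)$ has three arms, or that the translate of $\cN_\ell$ occurs at some point of the $\ell$-grid in $A(x;10\ell,3M\ell/4)$. Given $\alpha<2/3$, by \eqref{eq:arms} and Lemma \ref{few} we can choose $M$ and then $k_0$ so that $\prob(G(x,k))\le M^{-\alpha}$ for $k\ge k_0$. By Lemma \ref{count}, it suffices to show that $G(x,k)$ holds whenever $x$ is within distance $s$ of a site $x'\in H_s$ and $s\le\ell\le\delta n/(10M)$.

Follow $\gamma$ from $x'$ in both directions until it leaves $B(x,M\ell/2)$. The closed sites along the two halves form two paths. If these have no common site in $A(x;20\ell,M\ell/2)$, then together with $\cC$ they give three arms. Otherwise, choose a grid point $z$ within distance $\ell$ of a common site. The two visits to this site belong to distinct chords of $B(z,4\ell)$, since both arcs of $\gamma$ between the visits leave that ball.

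Each contact of these chords in $B(z,2\ell)$ splits $\gamma$ into two arcs. The arc passing by $x'$ lies in $B(x,M\ell)$, so it cannot enclose $\cC$. The contact is therefore a neck separating $x'$ from infinity, and it is $s$-large. As $x'\in H_s$, there are fewer than $s^{3/4-\epsilon}\le\ell^{3/4-\epsilon}$ such contacts. So the translate of $\cN_\ell$ occurs at $z$.
\end{proof}

\subsection{Harmonic measure}
\begin{prop}\label{Supper}
Let $r=n^b$, where $0<b<1$, and let $\epsilon>0$. Then $S(r)\le n^\epsilon(r/n)^{11/12}$ outside an event of probability tending to $0$.
\end{prop}
\begin{proof}
For a connected set $D$ crossing $A(x;\ell,M\ell)$, let $h(D)$ be the largest probability, over starting points on the outer boundary, that the walk reaches $B(x,\ell)$ before $D$. We claim that if $M$ is large and then $\ell$ is large, every $D$ satisfies
\begin{align}\label{eq:hq}
 h(D)^2\le M^{\epsilon}q(D)+M^{-3}.
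\end{align}
Take any sequence of such sets with $\ell\to\infty$. After rescaling and passing to a subsequence, they converge in the Hausdorff metric to a continuum $D_\infty$ which joins the two circles. As $D_\infty$ is connected, at most one component of its complement in the annulus joins the circles, and this component meets each circle in a single arc. It is thus a quad, of some length $T\ge\frac12\log M$. We set $T=\infty$ if there is no such component.

By the invariance principle and the Beurling estimate, $\limsup h(D)$ is at most the corresponding Brownian probability for $D_\infty$. That probability is at most $\frac8\pi e^{-T}$, by \cite[Theorem IV.5.2]{GM05}, applied with an arc of the outer circle from the starting point to $D_\infty$. This proves \eqref{eq:hq} along the subsequence if $T\ge2\log M$. Otherwise, the component contains a piecewise smooth quad of length at most $T+1$ which joins the circles and has positive distance from $D_\infty$. Then $\liminf q(D)\ge F(T+1)$, and \eqref{eq:hq} follows from \eqref{eq:F}.

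Let $h(x,k)$ be the maximum of $h(D)$ over the open clusters crossing $A(x;M^k,M^{k+1})$, or $0$ if there are none. These variables are independent for different $k$. By \eqref{eq:hq}, Lemma \ref{qlem} and \eqref{eq:arms}, we have $\E[h(x,k)^2]\le M^{-35/12+2\epsilon}$ for large $M$ and $k$.

By time reversal, $\mu(B(x,r))$ is at most a constant times the largest probability that a walk from $\partial B(0,3n/2)$ reaches $B(x,r)$ before $\cC$. If $\mu(B(x,r))>0$, then $\cC$ crosses all the above annuli with $2r\le M^k\le\delta n/(10M)$. The strong Markov property gives $\mu(B(x,r))\lesssim\prod_kh(x,k)$, the product being over these $k$. Summing over $x$,
\begin{align*}
 \E[S(r);\diam\cC\ge\delta n]\lesssim(n/r)^2(r/n)^{35/12-2\epsilon}.
\end{align*}
Since $\epsilon$ is arbitrary, Markov's inequality finishes the proof.
\end{proof}

\section{Two-point estimates}\label{two}
\subsection{Outline}
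We now prove that $H$, $\Gamma$ and $S(r)$ are as large as Section \ref{one} allows. Inside a $2$-slot, a second moment estimate gives each of the desired bounds with probability bounded below. We show that every long arc of $\Gamma$ passes through many $2$-slots, and that these can be resampled independently without changing which of them are accessible from infinity. One of them is then very likely to succeed.

\subsection{Exposed slots}
Let $W=m^{10}w$ and $W'=m^{11}w$, where $m$ is a new constant, and assume that $w$ is large and $20W'\le\delta n$. Call a point $z$ of the $(w/2)$-grid in $B(0,3n)$ \emph{regular} if $(z,w,W)$ is $\theta$-separated and each of $A(z;w,W)$ and $A(z;2W,W')$ is crossed by at most two interface arcs. Divide the grid into a bounded number of \emph{classes}, so that points in the same class are at distance at least $4W'$.

\begin{lem}\label{regular}
We can choose $m$, $\theta$ and $c>0$ so that the following holds outside an event of probability $O((n/w)^2e^{-ck})$. Every path in $B(0,2n)$ of diameter at least $kw$ passes within distance $w/2$ of at least $ck$ regular points of one class.
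\end{lem}
\begin{proof}
Fix a ball of radius $3W'$. The expected number of points $z'$ of the $W$-grid in it with four arms in $A(z';4W,W'/2)$ is $m^{3/4+o(1)}$. So with probability close to $1$, there are fewer than $m/100$ of them. Similarly, within distance $3W$ of a given point of the $W$-grid, there are fewer than $m^{10}/100$ points $z$ of the $(w/2)$-grid with four arms in $A(z;w,W)$, except with probability $m^{-5/2+o(1)}$. With probability close to $1$, this holds for all $O(m^2)$ points of the $W$-grid in the ball. Having fixed $m$, choose $\theta$ so that with probability close to $1$, all the triples $(z,w,W)$ in question are $\theta$-separated.

On these events, a path of diameter $W'$ near the centre of the ball has a point at distance at least $3W$ from the exceptional points $z'$. Within distance $W$ of it, the path has a point at distance at least $w$ from the exceptional points $z$. The grid point closest to the latter is regular. The events have a finite range of dependence on the $W'$-grid, so a Peierls argument completes the proof.
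\end{proof}

Fix a class. In the rest of this section, a \emph{slot} is a $2$-slot $(z,w,W)$ at a regular point of this class. Let $\cG$ be the $\sigma$-algebra generated by the slots, their insides as sets, and all colours outside the insides. Given $\cG$, the insides contain independent percolations. In each slot, one interface arc, the \emph{strand}, joins the two tips. Recolouring the inside changes the strand and nothing else on the interface loop through it, and it does not change which outside sites are connected.

The choice of $\cC$ is not $\cG$-measurable. We therefore consider all slots on the outer boundary of any cluster whose part outside the insides has diameter at least $10W'$, and let $\gamma$, $\Omega^*$ and $\Gamma$ refer to that cluster. Such a slot is \emph{exposed} if $\Gamma$ meets $B(z,w/2)$ for some colouring of its inside.

\begin{lem}\label{exposed}
\begin{enumerate}[(i)]
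\item Recolouring the inside of the slot at $z$ changes $\Omega^*$ only within $B(z,W')$. In particular, being exposed is $\cG$-measurable, and $\Omega^*\cap B(z,W')$ is determined by $\cG$ and the strand at $z$.
\item In an exposed slot, let $P$ be a self-avoiding closed path in the inside, whose two ends are adjacent to the closed sides of the two explored arcs ending at the tips. Then $P\subset\Omega^*$.
\end{enumerate}
\end{lem}
\begin{proof}
(i) The loop $\gamma$ changes only in $B(z,W)$. Let $v$ be a neck which cuts off a site $x\notin B(z,W')$. Both arcs of $\gamma$ determined by $v$ leave $B(z,W')$, since one encloses $x$ and the other encloses the cluster. As $z$ is regular, $v\notin B(z,2W)$. So the crosscut in $v$ is unaffected by the recolouring, and it still cuts off $x$. The same applies with the two colourings interchanged.

(ii) From each tip, follow $\gamma$ away from the inside until it first passes a site of $\Gamma\setminus B(z,W')$. Let $\Pi_1$ and $\Pi_2$ be the two paths of closed sites obtained in this way. They avoid the inside, and by (i) they do not depend on its colouring. They are disjoint. Indeed, in a colouring for which $\Gamma$ meets $B(z,w/2)$, a common site would separate that part of $\Gamma$ from the distant part of $\Gamma$, whereas $\Omega^*$ has no cut site. Hence $P$ extends, inside $\Pi_1\cup\Pi_2$, to a self-avoiding path in $\Omega$ between two sites of $\Omega^*$. By Section \ref{topo}, this path lies in $\Omega^*$.
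\end{proof}

\begin{lem}\label{runs}
Suppose that each exposed slot is declared \emph{rich} on an event which is determined by $\cG$ and its inside, and which has conditional probability at least $c_0>0$ given $\cG$. Then, outside an event of probability $O((n/w)^2e^{-ck})$, for every arc of the accessible perimeter of $\cC$ of diameter at least $kw$ there is a rich slot on $\gamma$ such that $\Gamma\cap B(z,w/2)$ lies on that arc. The same holds with $\gamma$ in place of $\Gamma$ and all slots in place of the exposed ones.
\end{lem}
\begin{proof}
The exposed slots on each loop, and their cyclic order, are $\cG$-measurable. There are $O((n/w)^2)$ runs of $ck/2$ consecutive exposed slots, and each fails to contain a rich one with conditional probability at most $(1-c_0)^{ck/2}$. We take a union bound over the runs and the classes. By Lemma \ref{regular}, the given arc meets $B(z,w/2)$ for $ck$ regular points of one class, and these are exposed slots. So there is a rich slot strictly between the first and the last of them. It has the stated property because $\Gamma$ and $\gamma$ have the same cyclic order. The proof for $\gamma$ is the same.
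\end{proof}

\begin{prop}\label{mass}
Let $1\le s\le r\le\delta n/10$.
\begin{enumerate}[(i)]
\item Every $x\in H$ is connected in $\Omega\cap B(x,r)$ to $\succeq r^{7/4}$ sites of $H$.
\item Every $x\in\Gamma$ is connected in $\Omega^*\cap B(x,r)$ to $\succeq(r/s)^{4/3}$ sites of $\Gamma$ at mutual distances at least $s$.
\end{enumerate}
\end{prop}
\begin{proof}
We prove (ii) first. We may assume that $r/s\ge n^\epsilon$ and that $s$ exceeds a large constant. Let $w=r/\log^3n$. In an exposed slot, count the points $y$ of the $s$-grid in $B(z,w/4)$ such that $B(y,s)$ meets both a path $P$ as in Lemma \ref{exposed} and an open path from the open face. This event implies three arms, and by gluing it has probability $\gtrsim\pi_3(s,w)$. On it, $B(y,s)$ meets both $\Omega^*$ and the cluster, and hence it meets $\Gamma$. Declare the slot rich if the event in \eqref{eq:PZ} occurs, and apply Lemma \ref{runs} to an arc of $\Gamma$ from $x$ to distance $r/2$. Here $k\asymp\log^3n$, so the exceptional probability is smaller than any power of $n$.

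For (i), count instead the closed sites with an open arm to the open face and a closed arm to the closed face. They lie along the strand. We use \eqref{eq:PZ} with $j=2$ and the last statement of Lemma \ref{runs}.
\end{proof}

\subsection{The two-point estimate for harmonic measure}
\begin{prop}\label{Slower}
Let $r=n^b$, where $0<b<1$, and let $\epsilon>0$. Then $S(r)\ge n^{-\epsilon}(r/n)^{11/12}$ outside an event of probability tending to $0$.
\end{prop}
\begin{proof}
Let $w=n/L$, where $L$ is a large constant, and let $K$ be a constant which will depend on $\epsilon$. Consider an exposed slot. Put $y_0=z+w/3$, and let $V$ be the component of $\Omega^*\cap B(z,3w/4)$ containing $y_0$, if there is one. It is simply connected. For $x$ in the $r$-grid in $B(z,w/100)$, let $E_x$ be the event that
\begin{enumerate}[(a)]
\item $B(x,2r)$ and $B(y_0,w/50)$ lie in $V$, and $\gamma$ meets $B(x,10r)$,
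\item no crosscut of $V$ of diameter at most $K$ separates $x$ from $y_0$,
\item three disjoint monochromatic paths in $V\setminus\Gamma$ join $B(x,r)$ to $B(y_0,w/100)$.
\end{enumerate}
Let $p(x)$ be the conditional probability of $E_x$ given $\cG$ and the strand, and let $Y=\sum_xp(x)$. This conditioning determines (a) and (b), and it leaves the colours in $V\setminus\Gamma$ independent and unbiased.

\emph{Step 1: the first moment.} We show that
\begin{align}\label{eq:first}
 \E[p(x)\mid\cG]\gtrsim\pi_6(r,w).
\end{align}
Take six well separated arms of alternating colours from $B(x,20r)$ to $\partial B(z,w/4)$, numbered cyclically so that the first is open. Attach the first to the open face and extend it into $B(x,9r)$. Attach the second and the sixth to the closed sides of the two explored arcs, and join them to each other by a path which passes between the first arm and $B(x,3r)$. This gives a path $P$ as in Lemma \ref{exposed}. Extend the other three arms, within $B(z,w/2)$, to $B(x,r)$ and to $B(y_0,w/100)$. We choose the corridors so that these three arms and the two balls in (a) lie in the region bounded by $P$ and the closed face. All this has probability $\gtrsim\pi_6(r,w)$.

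This region is surrounded by a closed circuit, so it contains no site of the cluster or of its hull, and in particular no neck. It is adjacent to more than one site of $P\subset\Omega^*$, so it lies in $\Omega^*\setminus\Gamma$. Thus (a) and (c) hold. If (b) fails, then the three arms, which have both colours, pass through a crosscut of diameter at most $K$. This crosscut is at distance $\gtrsim r$ from $B(x,r)$ and $\gtrsim w$ from $B(y_0,w/100)$. So some site at distance $\ell\ge r$ from $x$ has six arms from radius $2K$ to radius $c\ell$. Together with the arms around $x$, this has probability
\begin{align*}
 \lesssim\sum_{\ell\text{ dyadic},\ r\le\ell\le w}\pi_6(r,\ell)\cdot\ell^2\pi_6(2K,\ell)\cdot\pi_6(\ell,w)=o(\pi_6(r,w)),
\end{align*}
because $35/12>2$ and $r\to\infty$. This proves \eqref{eq:first}.

\emph{Step 2: the second moment.} Let $\ell=|x-y|\ge200r$. If $p(x)>0$, then the cluster crosses the annuli around $x$, and the paths in (c) avoid it and its neighbours. The same holds for $y$. By Lemma \ref{qlem},
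\begin{align*}
 p(x)\le Q(x;20r,\ell/3)\,Q(x;2\ell,w/4),\qquad p(y)\lesssim Q(y;20r,\ell/3)\,(\ell/w)^{23/24}.
\end{align*}
The three annuli are disjoint and lie inside the slot. By Lemma \ref{qlem} again,
\begin{align*}
 \E[p(x)p(y)\mid\cG]\lesssim\pi_6(r,\ell)^2\,\pi_6(\ell,w)\,(\ell/w)^{23/24}\asymp\pi_6(r,w)^2\,\frac{(\ell/w)^{23/24}}{\pi_6(\ell,w)}.
\end{align*}
For $|x-y|<200r$, we omit the inner factors and get the same bound with $\ell=200r$. The proportion of pairs at distance about $\ell$ is $O((\ell/w)^2)$, and $2+23/24>35/12$. Hence $\E[Y^2\mid\cG]\lesssim\E[Y\mid\cG]^2$. So with conditional probability at least $c_0>0$,
\begin{align}\label{eq:Y}
 Y\ge c(w/r)^2\pi_6(r,w).
\end{align}
We call the slot rich in this case. By Lemma \ref{runs}, there is a rich slot on the boundary of $\cC$, outside an event of probability $O(L^2e^{-cL})$.

\emph{Step 3: from three arms to two walks.} Suppose that $p(x)>0$. Map $V$ conformally onto a strip of width $\pi$, so that $x$ and $y_0$ go to points on its axis, at distance $T$ say. By (a), the balls in (c) have bounded hyperbolic diameter. So the paths in (c) cross at least $(T-C)/(T_0+1)-1$ quads of a fixed large length $T_0$, separated in the strip by gaps of length $1$. By (b) and (G), all points of the axis between $x$ and $y_0$ have $d_V\gtrsim K$.

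Choose $K$ large. Then Lemma \ref{rough} applies to each quad, and by the Beurling estimate no hexagon meets two of them. Hence $p(x)\lesssim e^{-(2-2\epsilon)T}$. On the other hand, Brownian motion in the strip passes from a small neighbourhood of one point of the axis to that of a point $T_0$ further on with probability at least $ce^{-T_0}$, where $c$ is absolute. We can require it to stay in a compact set. By Koebe's distortion theorem and the invariance principle, the walk in $V\setminus\Gamma$ satisfies the same bound, with a smaller absolute constant, if $K$ is large. For large $T_0$, iterating gives $u(x)\gtrsim e^{-(1+\epsilon)T}u(y_0)$. Therefore
\begin{align}\label{eq:up}
 u(x)^2\gtrsim p(x)^{1+3\epsilon}u(y_0)^2 .
\end{align}

Next, we claim that $u(x)\lesssim\mu(B)$, where $B=B(x,100r)$. In $B$ we can write $u=h-G\mu$, where $h\ge u$ is harmonic and $G$ is the Green's function of $B$. By the Harnack inequality, $G\mu\gtrsim u(x)$ on $\cC\cap B(x,50r)$. By (a), we can choose $r$ sites of this set, the $i$th of them at distance $11r+i+O(1)$ from $x$. The average of $G(\cdot,v)$ over these sites is bounded uniformly in $v$, and the claim follows.

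The points with $p(x)<n^{-4}$ contribute $O(n^{-2})$ to $Y$. So in a rich slot, \eqref{eq:Y} and \eqref{eq:up} give
\begin{align*}
 S(r)\gtrsim\sum_{x:\,p(x)>0}u(x)^2\gtrsim n^{-13\epsilon}(r/n)^{11/12}u(y_0)^2 .
\end{align*}

\emph{Step 4: reaching the slot.} It remains to bound $u(y_0)$ from below. Recall that $B(y_0,w/50)\subset\Omega^*$, and consider the hyperbolic geodesic from $y_0$ to $\infty$ in $\Omega^*\cup\{\infty\}$. If it stays at distance at least $\eta n$ from the boundary, then $u(y_0)\ge c(\eta)$ by the Harnack inequality. Otherwise, for small $\eta$, (G) gives a crosscut of diameter $\lesssim\eta n$ which separates $B(y_0,w/100)$ from infinity. Both arcs of $\Gamma$ between its ends then have diameter $\gtrsim w$, which gives four disjoint closed arms.

Next to each end of the crosscut there is a site of $\cC$. These two sites are not joined by an open path within distance $w/1000$, since with the crosscut such a path would surround $y_0$. So there are also two disjoint open arms. The probability that six arms from radius $C\eta n$ to radius $w/1000$ occur anywhere in $B(0,2n)$ is at most $C(L)\eta^{11/12+o(1)}$. We let $n\to\infty$, then $\eta\to0$, and then $L\to\infty$. Since $\epsilon$ is arbitrary, the proof is complete.
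\end{proof}

\section{Impedance and dimension spectrum}\label{final}
Let $\lambda=n^{-a}$ and recall $\sigma$ from \eqref{eq:sigma}. With $s=r\wedge\lambda^{-2/5}$, we have
\begin{align}\label{eq:sigma2}
 \sigma(r)=\lambda s^{7/4}(r/s)^{4/3},\qquad \lambda s^{7/4}\le s^{-3/4},
\end{align}
with equality in the second relation when $r\ge\lambda^{-2/5}$. We write $\cE_\lambda(f;B)$ for the part of the energy which comes from the edges and sites in $B$.

If $f$ vanishes outside $B(0,2n)$, then summation by parts gives $\cE_\lambda(u+f)=1/R(\infty)-2\langle\mu,f\rangle+\cE_\lambda(f)$, where $\langle\mu,f\rangle=\sum_{x\in\Gamma}\mu(x)f(x)$. Optimizing over such $f$, we get
\begin{align}\label{eq:var}
 \Delta:=\frac1{R(\infty)}-\frac1{R(\lambda)}=\sup_f\frac{\langle\mu,f\rangle^2}{\cE_\lambda(f)} .
\end{align}
The same formula holds for the filled electrode.

\subsection{Upper bound}
The upper bound on the impedance comes from the following trace inequality.

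\begin{lem}\label{trace}
For $x\in\Gamma$, $1\le r\le\delta n/10$ and every function $f$,
\begin{align*}
 f(x)^2\preceq\big(1+1/\sigma(r)\big)\,\cE_\lambda(f;B(x,4r)).
\end{align*}
The same holds with $\sigma^*$ and $\cE_\lambda^*$.
\end{lem}
\begin{proof}
Let $s=r\wedge\lambda^{-2/5}$, and let $x_1,\dots,x_N$ be the sites given by Proposition \ref{mass}(ii). By Lemma \ref{linked}(ii) and \eqref{eq:chain},
\begin{align*}
 (f(x)-f(x_i))^2\preceq\cE^*_\lambda(f;B(x,3r)).
\end{align*}
By Proposition \ref{mass}(i) and Lemma \ref{linked}(i), there are $\succeq s^{7/4}$ sites $y\in H\cap B(x_i,s)$ such that $(f(x_i)-f(y))^2\preceq s^{3/4}\cE_\lambda(f;B(x_i,3s))$. Averaging over them gives
\begin{align*}
 f(x_i)^2\preceq\big(s^{3/4}+\lambda^{-1}s^{-7/4}\big)\,\cE_\lambda(f;B(x_i,3s)).
\end{align*}
The balls $B(x_i,3s)$ have bounded overlap. We average over $i$ and use \eqref{eq:sigma2}. For the filled electrode, we take $s=1$ and use that $\lambda\sum_if(x_i)^2\le\cE^*_\lambda(f;B(x,r))$.
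\end{proof}

\subsection{Lower bound}
For the lower bound we need a test function which decays inside the fjords.

\begin{lem}\label{test}
Let $\epsilon>0$ and $r=n^b$, where $0<b\le1$. There is a function $\psi:\Omega\to[0,1]$, equal to $1$ on $\Omega^*$, such that $\cE_\lambda(\psi;B(y,r))\preceq n^{2\epsilon}\sigma(r)$ for all $y$. Moreover, $\cE^*_\lambda(1;B(y,r))\preceq\sigma^*(r)$.
\end{lem}
\begin{proof}
The last statement is Proposition \ref{shallow} with $s=1$, because $\Gamma\subset H_1$. If $r\le\lambda^{-2/5}$, we take $\psi=1$ and use Corollary \ref{armcount}. Otherwise, let $s=\lambda^{-2/5}$, $\rho=s^{3/4-\epsilon}$ and
\begin{align*}
 \psi=(1-D_s/\rho)_+ .
\end{align*}
Two adjacent sites are separated from infinity by the same necks, except possibly the two sites themselves. So $\psi$ changes only along edges at an $s$-large neck in $H_s$, and then by at most $1/\rho$. Also, $\psi=0$ on $H\setminus H_s$. By Corollary \ref{armcount}, a ball of radius $s$ contains $\preceq s^{3/4}$ necks which are $s$-large and $\preceq s^{7/4}$ sites of $H$. Hence, by Proposition \ref{shallow} and \eqref{eq:sigma2},
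\begin{align*}
 \cE_\lambda(\psi;B(y,r))\preceq(r/s)^{4/3}\big(s^{3/4}\rho^{-2}+\lambda s^{7/4}\big)\lesssim s^{2\epsilon}\sigma(r).
\end{align*}
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose first that $a<8/5$, and let $r=\lambda^{-5/8}$, so that $\sigma(r)=1$. By Lemma \ref{trace} and the Cauchy--Schwarz inequality, every $f$ satisfies
\begin{align*}
 |\langle\mu,f\rangle|\le\sum_{x\in r\mathbb T}\mu(B(x,r))\max_{\Gamma\cap B(x,r)}|f|\preceq S(r)^{1/2}\cE_\lambda(f)^{1/2}.
\end{align*}
So $\Delta\preceq S(r)$ by \eqref{eq:var}. Conversely, let $\chi_x\ge0$ be a $(1/r)$-Lipschitz function which equals $1$ on $B(x,r)$ and vanishes outside $B(x,2r)$. With $\psi$ from Lemma \ref{test}, put
\begin{align*}
 f=\psi\sum_{x\in r\mathbb T}\mu(B(x,r))\chi_x .
\end{align*}
Then $\langle\mu,f\rangle\ge S(r)$ and
\begin{align*}
 \cE_\lambda(f)\lesssim\sum_{x\in r\mathbb T}\mu(B(x,r))^2\big(1+\cE_\lambda(\psi;B(x,3r))\big)\preceq n^{2\epsilon}S(r).
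\end{align*}
So $\Delta\succeq n^{-2\epsilon}S(r)$. Propositions \ref{Supper} and \ref{Slower} now give $\Delta=n^{o(1)}(r/n)^{11/12}$. This tends to $0$ and $R(\infty)\asymp1$, so
\begin{align*}
 Z(\lambda)\asymp\Delta=n^{o(1)}\lambda^{-55/96}n^{-11/12}.
\end{align*}

Suppose next that $a>8/5$, so that $\sigma(n)$ is a negative power of $n$. The function of Lemma \ref{test} with $r=n$ shows that $1/R(\lambda)\preceq n^{2\epsilon}\sigma(n)$. Let $v$ be the minimizer in the definition of $R(\lambda)$. If $v\le1/2$ on $\Gamma$, then testing $R^*(\infty)$ with $(2v-1)_+$ gives $R(\lambda)\le4R(\infty)$, contrary to the previous bound. So $v(x)>1/2$ for some $x\in\Gamma$, and Lemma \ref{trace} with $r=\delta n/10$ gives $R(\lambda)\preceq1/\sigma(n)$. Thus $Z(\lambda)=n^{o(1)}/\sigma(n)$, which gives the second and third cases of the theorem. The value $a=8/5$ follows because $Z$ is monotone in $\lambda$ and the exponent is continuous in $a$.

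For $Z^*$, we repeat the argument with $\sigma^*$ and $\psi=1$. Now $r=\lambda^{-3/4}$, and the transition is at $a=4/3$.
\end{proof}

\subsection{The spectrum of the fjords}
\begin{proof}[Proof of Theorem \ref{spectrum}]
To reach $x$, the walk has to pass every neck which separates $x$ from infinity. At its first visit to each of them, it steps into $\cC$ with probability at least $1/6$. Hence $\omega(x)\le(5/6)^{D_s(x)}$ for every $s$. If $b<3/4$, take $\epsilon$ small and define $s\le n$ by $s^{3/4-\epsilon}=10n^b$. Every site with $\omega(x)\ge\exp(-n^b)$ lies in $H_s$, and by Proposition \ref{shallow} and Corollary \ref{armcount},
\begin{align*}
 |H_s|\preceq(n/s)^{4/3}s^{7/4}=n^{4/3}s^{5/12}.
\end{align*}
Letting $\epsilon\to0$ gives the upper bound. For $b\ge3/4$, we use $|H|\preceq n^{7/4}$.

For the lower bound, let $0<b'<b\wedge\frac34$ and $s=n^{4b'/3}$. By both parts of Proposition \ref{mass}, there are $\succeq(n/s)^{4/3}s^{7/4}=n^{4/3+5b'/9}$ sites $y\in H$, each connected in $\Omega\cap B(x,s)$ to some $x\in\Gamma$. We bound $\omega(y)$ for such a site.

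A highest site of $\Gamma$ borders a half-plane disjoint from $\cC$, so the walk from infinity visits it before $\cC$ with probability at least $n^{-C}$. The number of disjoint closed paths of diameter $\delta n/20$ in $B(0,2n)$ has exponential tails, so $\Gamma$ is a union of $\preceq1$ arcs of diameter at most $\delta n/10$. We apply Lemma \ref{linked}(ii) along these arcs until we reach $x$, and then Lemma \ref{linked}(i) from $x$ to $y$. By \eqref{eq:chain} and the strong Markov property,
\begin{align*}
 \log(1/\omega(y))\preceq s^{3/4}=n^{b'}.
\end{align*}
So with probability tending to $1$, all these sites satisfy $\omega(y)\ge\exp(-n^b)$. We let $b'$ increase to $b\wedge\frac34$.
\end{proof}

\end{document}
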